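\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\AAA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Harder's theorem for isotropic groups in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Harder showed in 1967 that Zariski locally trivial torsors under a generically quasi-split simply connected group over a Dedekind domain are trivial~\cite[Satz 3.3]{Har}. Panin and Stavrova weakened the assumption on the group as follows.

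\begin{thm}\cite{PS}\label{th:PS}
Let $G$ be a simply connected semisimple group over a Dedekind domain $A$ with fraction field $L$. If all simple factors of $G_L$ are isotropic, then every $G$-torsor over $A$ with an $L$-point is trivial.
\end{thm}

We extend this to regular rings of higher dimension, for groups that need not be split or defined over a field.

A \emph{simple} group will mean a simply connected semisimple group scheme with irreducible absolute root system. Every simply connected semisimple group is a product of Weil restrictions of such groups. A simple group is \emph{isotropic} if it has a proper parabolic subgroup. For a domain $A$ with fraction field $L$ we write
$$\Ker(A,G)=\ker\bigl(H^1_{\text{\it \'et}}(A,G)\to H^1_{\text{\it \'et}}(L,G)\bigr).$$
To an isotropic simple $L$-group we attach a number $n(G_L)$ according to its \emph{relative} root system:
$$
\begin{array}{c|c|c|c|c|c|c}
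\text{type}&\begin{array}{c}G_2,\\ \text{split }A_r\ (r\ge2)\end{array}&\begin{array}{c}F_4,\ B_r\ (r\ge3),\\ D_r\ (r\ge4)\end{array}&E_6&E_7&E_8&\text{other}\\ \hline
n(G_L)&2&3&4&5&7&1
\end{array}
$$
In mixed characteristic we need the following condition.

\begin{itemize}
\item[$(*)$] For every prime $p$ of $A$ of height $\ge2$, either $A_p$ contains a field, or it contains a discrete valuation ring $O$ of mixed characteristic with perfect residue field such that a prime element of $O$ is a regular parameter of $A_p$, and $G_{A_p}$ is extended from an isotropic $O$-group.
\end{itemize}

It holds for all $G$ if $A$ is Dedekind or contains a field. It also holds if $A$ is smooth over a ring of integers $O$ and $G$ comes from an isotropic $O$-group.

\begin{thm}\label{th:main}
Let $A$ be a regular domain with fraction field $L$, and let $G$ be a simple $A$-group satisfying $(*)$. Assume that $G_L$ is isotropic and $\dim A\le n(G_L)$. Then there is a natural bijection of pointed sets
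$$c:\Ker(A,G)\longrightarrow \CH^2(A).$$
In particular, $\Ker(A,G)$ is trivial if and only if $\CH^2(A)=0$.
\end{thm}

The map $c$ is the second Chern class defined by the canonical extension of $G$ by $K_2$. The case $\dim A=1$ is Theorem~\ref{th:PS}. The bound on $\dim A$ is optimal for every split group, except possibly for $G_2$ (Proposition~\ref{pr:sharp}).

Our second theorem applies to every isotropic group, including those of rank one. Let $P$ be a proper parabolic subgroup of a simple group $G$, given by a cocharacter $\lambda$. On a geometric fibre choose simple roots $\Pi$ for which $\lambda$ is dominant. Let $\theta$ be the highest root, and let $\tilde\Pi=\Pi\cup\{\alpha_0\}$ be the extended Dynkin diagram. Set
$$N=\langle\theta,\lambda\rangle,\qquad J=\{\alpha\in\Pi:\langle\alpha,\lambda\rangle>0\}.$$
Let $C$ be the connected component of $\alpha_0$ in $\tilde\Pi\setminus J$, and let $\delta(G,P)\ge1$ be the distance from $\alpha_0$ to $J$ in $\tilde\Pi$. The roots of weight $\pm N$ define commutative unipotent subgroups $U_\pm$. They generate a semisimple group with diagram $C$, a normal subgroup of the centralizer of $\lambda(\mu_N)$. We denote its simply connected cover by $\iota:H\to G$. The group $H$ has opposite parabolic subgroups $P_H,P_H^-$ with unipotent radicals $U_+,U_-$. If $P_L$ is minimal, $H_L$ is the group of relative type $A_1$ attached to the highest relative root.

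\begin{thm}\label{th:red}
Let $A$ be a regular domain, and let $G$ be a simple $A$-group with a proper parabolic subgroup $P$. Assume that either
\begin{enumerate}
\item $\dim A\le2$, or
\item $A$ contains a field and $\dim A\le\min\bigl(\delta(G,P)+1,\ \delta(H,P_H)+2\bigr)$.
\end{enumerate}
Then every generically trivial $G$-torsor over $A$ is induced from a Zariski locally trivial $H$-torsor.
\end{thm}

Case (1) allows arbitrary ramification. In case (2) the bound is $4$ for the Tits indices $E_{6,2}^{28}$ and $E_{8,1}^{91}$, where $H$ is of type $D_5$ and $D_8$.

For $\SL_r$, Theorem~\ref{th:main} is a classical consequence of the theorems of Serre and Bass. Over smooth affine varieties, Asok, Hoyois and Wendt proved it for split $G_2$~\cite{AHW3}, and Wendt classified the generically trivial torsors under split spin groups in dimension $\le3$~\cite{We}. We use the affine descent formalism of~\cite{AHW1}. The model for \S\ref{sec:gr} is the Bott--Samelson computation of the first homotopy groups of a compact Lie group from the cells of its loop space~\cite{BS}.

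We do not know whether $(*)$ can be removed from Theorem~\ref{th:main}. This would include the Grothendieck--Serre conjecture for split $E_8$ over ramified regular local rings of dimension $\le7$. We do not claim that the bound in Theorem~\ref{th:red} is optimal.

\section{Torsors and polynomial homotopies}

Let $E_P(R)\subseteq G(R)$ be the subgroup generated by the $R$-points of the unipotent radicals of $P$ and of an opposite parabolic subgroup. We use the following known results. In (A)--(C), $R$ is a regular local ring, and $T$ always denotes a finite set of variables.

\begin{enumerate}
\item[(A)] Generically trivial torsors under a reductive $R$-group are trivial if $R$ contains a field~\cite{FP,Pa2}. The same holds for isotropic simple groups if $R$ is geometrically regular over a discrete valuation ring~\cite{CF}.
\item[(B)] For isotropic simple $G$, Zariski locally trivial $G$-torsors over $R[T]$ are trivial if $R$ contains a field~\cite{Ce}. The same holds if $R$ is geometrically regular over a discrete valuation ring $O$ and $G$ comes from an isotropic $O$-group (\cite{GuL} and Popescu's theorem).
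\item[(C)] If $R$ contains a field, $t$ is a regular parameter, and $G$ is a simple $R$-group with $G_{R/t}$ isotropic, then $\Ker(R_t,G)$ and $\Ker(R_t,G^{ad})$ are trivial~\cite{Ce}.
\item[(D)] Let $G$ be a simple group over a regular ring $S$. A $G$-torsor over $S[T]$ that is extended from $S_m$ for every maximal ideal $m$ is extended from $S$~\cite[Theorem 3.2.5]{AHW2}.
\item[(E)] If a simple $S$-group $G$ contains $\Gm^2$, then $E_P(S)$ is independent of $P$~\cite{PeS}. If moreover $S$ is regular and contains a field, then $G(S[T])=G(S)E_P(S[T])$~\cite{St}.
\end{enumerate}

Let $R\to R'$ be a flat map of Noetherian domains with $R/t\cong R'/t$, $t\ne0$. Torsors over $R$ are patched from torsors over $R'$ and $R_t$. If $P$ is defined over $R_t$, then
\begin{equation}\label{eq:dense}
E_P(R'_t)\subseteq E_P(R_t)\,G(R').
\end{equation}
Indeed, $R_t$ is $t$-adically dense in $R'_t$, unipotent radicals are isomorphic as schemes to vector bundles, and $G(R')$ is an open subgroup of $G(R'_t)$. This is the approximation used in~\cite{PS}.

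Put $Y=H/P_H^-$. Let $\varpi$ be the cocharacter of $H^{ad}$ that has weights $\mp1$ on $U_\pm$ and centralizes $P_H\cap P_H^-$. Define
$$\phi:H(R)\to G(R_t),\qquad \phi(h)=\iota\bigl(\varpi(t)h\varpi(t)^{-1}\bigr).$$
It multiplies $U_+$ by $t^{-1}$ and $U_-$ by $t$.

The next lemma is~\cite[Lemme 4.5]{Gil} for complete discrete valuation rings. For quasi-split groups in dimension two, compare~\cite{Ni,Guo}.

\begin{lem}\label{lem:two}
Let $R$ be a regular local ring of dimension $\le2$ with a regular parameter $t$. Let $G$ be a simple $R$-group with a proper parabolic subgroup $P$. Then $G(R_t)=E_P(R_t)G(R)$ and $\Ker(R,G)=1$.
\end{lem}
\begin{proof}
Let $R'$ be the $t$-adic completion of $R$, let $B=R/t$, and let $K$ be the fraction field of $B$. By~\eqref{eq:dense} it is enough to prove the first claim for $R=R'$. Since $\dim B\le1$, a minimal parabolic subgroup of $G_K$ contained in $P_K$ extends to $B$, and then lifts to $R$. By (E) we may thus assume that $P_K$ is minimal.

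Let $V$ be the completion of $R_{(t)}$, and consider the building of $G(V_t)$~\cite[5.1, 5.2]{BT}. The group $G(V)$ is the stabilizer of a vertex $o$, and $P_K$ defines a chamber $\mathfrak c$ containing $o$. The chambers containing $o$ are parametrized by $(G/P)(K)=(G/P)(B)$. The chambers containing the face of $\mathfrak c$ opposite to $o$ are parametrized by $Y(K)=Y(B)$, and $\phi(H(R))$ acts on them through $H(B)$. By~\cite[XXVI, 5.2]{SGA3}, the subgroups $E_P(R)$ and $\phi(E_{P_H}(R))$ of $E_P(R_t)$ are transitive on these two sets. So all chambers adjacent to $\mathfrak c$ lie in its $E_P(R_t)$-orbit, and hence all chambers do. Thus $G(V_t)=E_P(R_t)G(V)$. The first claim follows, because $R_t\cap V=R$.

By Theorem~\ref{th:PS}, a generically trivial torsor is trivial over $R_t$ and over $R_{(t)}$. So it is trivial over $K$, then over $B$, and then over $R'$. It is trivial by the first claim for $R'$ and~\eqref{eq:dense}.
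\end{proof}

Call a regular domain $S$ \emph{good} for $G$ if $\Ker(S_p[T],G)=1$ for all primes $p$ and all $T$. By (A) and (B), the local rings in (B) are good. The next lemma lets us assume isotropy at the generic point only.

\begin{lem}\label{lem:good}
Let $R$ be a regular local ring containing a field, with fraction field $L$, and let $G$ be a simple $R$-group. If $G_L$ is split, or if $\dim R\le3$ and $G_L$ has relative rank $\ge2$, then $R$ is good.
\end{lem}
\begin{proof}
If $G_L$ is split, then $G$ is split by (A), and (B) applies. In the other case let $J_0$ be the type of a minimal parabolic subgroup of $G_L$.

Let $S$ be a regular domain of dimension $\le2$ over which $G$ generically has a parabolic subgroup of type $J_0$. Then some twist of $G_S$ by a generically trivial $G^{ad}$-torsor has such a subgroup over $S$. To see this, write $G_S$ as a twist of a quasi-split group by a torsor under its adjoint group. This torsor reduces to the standard parabolic subgroup of type $J_0$ outside finitely many points of codimension $2$. The induced torsor under the Levi subgroup extends to $S$ by~\cite[Th\'eor\`eme 6.13]{CTS}, and gives the required twist.

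If $\dim R\le2$, this and (A) show that $G$ is isotropic, and (B) applies. Let $\dim R=3$, let $t$ be a regular parameter, and let $R'$ be the $t$-adic completion. The same argument gives a parabolic subgroup of type $J_0$ over $R/t$, hence over $R'$. Taking $S=R_t$ and using (C), we also get one, say $P$, over $R_t$.

Let $E$ be a generically trivial torsor over $R[T]$. By (A) it is Zariski locally trivial, so it is trivial at $T=0$. By (B) and (D) it is trivial over $R'[T]$ and $R_t[T]$. So it is patched by some $g\in G(R'_t[T])$ with $g(0)=1$. By (E) we have $g\in E_P(R'_t[T])$, and~\eqref{eq:dense} shows that $E$ is trivial.
\end{proof}

Let $R[\Delta^i]=R[T_0,\dots,T_i]/(\sum T_j-1)$. Consider the groupoid of those $G$-torsors over $R[\Delta^i]$ that are extended from Zariski locally trivial torsors over $R$. Let $\cX_G(R)$ be the realization of this simplicial groupoid. Then $\pi_0\cX_G(R)=H^1_{Zar}(R,G)$, and the loop space at the trivial torsor is $|G(R[\Delta^\bullet])|$. Fibres and cartesian squares of spaces are meant in the homotopical sense.

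\begin{lem}\label{lem:exc}
Let $R$ be a regular domain and $G$ a simple $R$-group.
\begin{enumerate}
\item $\cX_G$ extends from affine opens to a Zariski sheaf of spaces on $\Spec R$.
\item If $R$ is good and $R\to R'$ is a flat map of regular domains with $R/t\cong R'/t$, $t\neq0$, then $\cX_G(R)\simeq\cX_G(R')\times_{\cX_G(R'_t)}\cX_G(R_t)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (2), the patched torsor over $R[\Delta^i]$ is generically trivial. By goodness and (D) it is extended from a Zariski locally trivial torsor. So the square is cartesian in each simplicial degree. Since the simplicial sets of components are constant, it remains cartesian after realization~\cite[Lemma 4.2.1]{AHW1}. By (D) the same argument applies to a covering of any smooth affine $R$-scheme by two principal opens. This implies (1) by~\cite[Theorem 3.3.4]{AHW1}.
\end{proof}

A map of spaces is $k$-connected if its fibres are $(k-1)$-connected, where $(-1)$-connected means non-empty. For a point $x$ of a scheme $X$ put $X_x=\Spec\mathcal O_{X,x}$ and $X_x^\circ=X_x\setminus\{x\}$. Sheaves are evaluated on these by passing to the colimit. The following argument is standard, cf.~\cite[\S3]{CM}.

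\begin{lem}\label{lem:sheaf}
Let $F$ be a Zariski sheaf of spaces on a Noetherian scheme $X$ of finite dimension, and let $k\ge0$.
\begin{enumerate}
\item If all maps $F(X_x)\to F(X_x^\circ)$ are $k$-connected, then $F(X)$ is $(k-1)$-connected.
\item If each $F(X_x)$ is $(k-1+\dim\overline{\{x\}})$-connected, then $F(X)$ is $(k-1)$-connected.
\item Let $X=\Spec R$ be local with closed point $x$, and let $t\in R$ be a non-unit. If $F(R_y)\to F((R_y)_t)$ is $(k+\dim R-\dim R_y)$-connected for all primes $y\ni t$, then $F(X)\to F(X_x^\circ)$ is $k$-connected.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $k=0$, and let $V$ be a maximal open with $F(V)\ne\emptyset$. If $x$ is a generic point of $X\setminus V$, a section over $V$ can be glued with a section near $x$, which is a contradiction. For $k>0$, apply induction to the sheaf of paths between two global sections.

(2) By induction on $\dim X$, each $F(X_x^\circ)$ is $k$-connected. So (1) applies.

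(3) Let $j:\Spec R_t\to X_x^\circ$ be the inclusion. Apply (2), with $k+1$ in place of $k$, to the fibres of $F\to j_*j^*F$ on $X_x^\circ$. This shows that $F(X_x^\circ)\to F(R_t)$ is $(k+1)$-connected. Since $F(X)\to F(R_t)$ is $k$-connected, the claim follows.
\end{proof}

Let $\cK_2$ be the Zariski sheaf associated with $K_2$.

\begin{lem}\label{lem:K2}
Let $R$ be a regular domain with fraction field $L$, such that each local ring of $R$ contains a field or is geometrically regular over a discrete valuation ring.
\begin{enumerate}
\item The Gersten complex resolves $\cK_2$ on every smooth $R$-scheme, and $H^*(R,\cK_2)=H^*(R[T],\cK_2)$.
\item For a simple $R$-group $G$, the central extensions of $G$ and of $G_L$ by $\cK_2$ form equivalent categories.
\end{enumerate}
\end{lem}
\begin{proof}
Exactness is known for regular local rings containing a field~\cite{Pa1}, and for local rings essentially smooth over a discrete valuation ring~\cite{Bl,GL}. Let $S$ be local and geometrically regular over a discrete valuation ring whose prime element $\pi$ is not a unit in $S$. Since $S_\pi$ contains a field, exactness for $S$ means that $H^i(S_\pi,\cK_2)=0$ for $i>0$ and that
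$$0\to K_2(S)\to H^0(S_\pi,\cK_2)\to(S/\pi)^*\to0$$
is exact. These statements pass to filtered colimits, so they follow from Popescu's theorem.

For $Z$ smooth over $R$, filter the Gersten complex of $Z$ by codimension in $\Spec R$. A point $x$ of codimension $q$ contributes the Gersten complex of $Z_x$ for $K_{2-q}$. For affine spaces this reduces homotopy invariance to the case of fields.

For $Z=G^m$, the fibres have only constant units and trivial Picard group. So only the generic point contributes to $H^*(Z,\cK_2)/H^*(R,\cK_2)$. Hence $\cK_2$-torsors trivialized along the unit section are the same on $G^m$ and on $G_L^m$. This proves (2), since central extensions are multiplicative torsors~\cite[\S1]{BD}.
\end{proof}

By~\cite[Theorem 4.7]{BD}, central extensions of $G_L$ have no non-trivial automorphisms and are classified by invariant quadratic forms on the coroot lattice. So $G$ has a unique central extension
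$$1\to\cK_2\to\tilde G\to G\to1$$
of big Zariski sheaves that restricts to the Steinberg extension on a long root subgroup $\SL_2$ of the geometric generic fibre. Its boundary map is
$$c:H^1_{Zar}(R,G)\to H^2(R,\cK_2)=\CH^2(R).$$

\section{The affine Grassmannian}\label{sec:gr}

In this section $B$ is a Noetherian local ring, $G$ is a simple $B$-group with a proper parabolic subgroup $P$, and $\delta=\delta(G,P)$. Let $\Gr=\Gr_G$ be the affine Grassmannian in the variable $t$, with base point $e$. We regard $G$ and $\phi(H)$ as subgroups of the loop group. The map $h\mapsto\phi(h)e$ induces a morphism $Y\to\Gr$.

\begin{prop}\label{pr:cell}
The morphism $Y\to\Gr$ is an embedding. If $i+\dim B\le\delta$, then every $\xi\in\Gr(B[\Delta^i])$ whose faces lie in $Y$ is joined to an element of $Y(B[\Delta^i])$ by $\AAA^1$-homotopies that are constant on the faces.
\end{prop}

We recall some facts from~\cite{Fa}. The kernel $\Omega$ of $G[t^{-1}]\to G$ is identified with an open neighbourhood of $e$. Over an algebraically closed field, let $I^-\subseteq G[t^{-1}]$ be the preimage of the negative Borel subgroup. For $\Gamma\subseteq\tilde\Pi$ let $W_\Gamma$ be the corresponding subgroup of the affine Weyl group. Then $\Gr$ is the disjoint union of the locally closed sets $I^-we$, where $w$ is minimal in $wW_\Pi$. For $x\in I^-we$ put $\ell(x)=\ell(w)$. This function is bounded on any family parametrized by a Noetherian scheme.

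\begin{lem}\label{lem:open}
There is an open $\Theta\subseteq\Gr$, containing $Y$ as a closed subscheme, with an $\AAA^1$-deformation retraction onto $Y$ that fixes $Y$. It contains every geometric point $x$ with $\ell(x)\le\delta$.
\end{lem}
\begin{proof}
Let $\Gm$ act on the loop group and on $\Gr$ by
$$s\cdot g(t)=\lambda(s)^{-1}g(s^{-N}t)\lambda(s).$$
The root $\alpha$ in degree $t^{-k}$ has weight $kN-\langle\alpha,\lambda\rangle$. So $\phi(H)$ is fixed pointwise. On the tangent space $t^{-1}\Lie(G)[t^{-1}]$ of $\Omega$ all weights are $\ge0$, and the part of weight zero is $t^{-1}\Lie(U_+)$.

The ind-scheme $\Omega$ is a union of affine schemes of finite type, stable under this action and under loop rotation. Loop rotation grades their coordinate rings positively, so these rings are generated by bihomogeneous lifts of cotangent vectors at $e$. Hence the action extends to $\AAA^1\times\Omega\to\Omega$, and the fixed locus is closed in an affine space of dimension $\dim U_+$. The fixed locus contains $\phi(U_+)$, so it equals $\phi(U_+)$.

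Put $\Theta=\phi(H)\Omega$. The extended action on $H\times\Omega$ descends to $\Theta$, since such an extension is unique. The fixed locus of $\Theta$ is $\phi(H)e$. The stabilizer of $e$ in $H$ contains $P_H^-$ and meets $U_+$ trivially, so this orbit is $Y$. This gives the retraction.

Let $w\ne1$ be minimal in $wW_\Pi$. Its support is connected and contains $\alpha_0$. If $\ell(w)\le\delta$, the support does not reach $J$, so $w\in W_C$ has a representative in $\phi(H)$. For $b\in I^-$ the limit of $s\cdot b$ at $s=0$ exists and lies in $M\phi(H)$, where $M$ is the centralizer of $\lambda$. Since $M$ normalizes $\phi(H)$ and fixes $e$, the limit of $s\cdot bwe$ lies in $Y$. As $\Theta$ is open and $\Gm$-stable, $bwe\in\Theta$.
\end{proof}

\begin{lem}\label{lem:codim}
Let $x$ be a geometric point of $\Gr$, and let $r>\ell(x)+2\delta$. The tuples in $(H\times G)^r$ with
$\ell\bigl(\phi(h_r)g_r\cdots\phi(h_1)g_1x\bigr)>\delta$
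form a set of codimension $>\delta$.
\end{lem}
\begin{proof}
Let $K$ be $G$ or $\phi(H)$, with simple roots $\Gamma=\Pi$ or $C$ and Borel subgroups $B_K^\pm$. Let $y\in I^-we$, and let $w'$ be minimal in $W_\Gamma wW_\Pi$. Write $y=ukw'e$, where $k\in K$ and $u$ is in the unipotent radical of the negative parahoric subgroup $I^-K$. The group $B_K^+$ fixes $w'e$. So if $gk\in B_K^-vB_K^+$, a condition of codimension $\ell(v)$ on $g\in K$, then $gy\in I^-vw'e$. Applying this to $G$ and then to $\phi(H)$, we obtain two statements.
\begin{enumerate}
\item The pairs with $\ell(\phi(h)gy)\ge\ell(y)+j$ have codimension $\ge j$.
\item A general pair satisfies $\ell(\phi(h)gy)\le\max(\ell(y)-1,0)$.
\end{enumerate}
For (2), note that an element $w'\ne1$ which is minimal in $W_\Pi w'W_\Pi$ is shortened by left multiplication with the reflection in $\alpha_0\in C$.

Let $\ell_j$ be the value of $\ell$ after $j$ steps. Give step $j$ the cost $0$ if $\ell_j\le\max(\ell_{j-1}-1,0)$, and the cost $\max(1,\ell_j-\ell_{j-1})$ otherwise. By (1) and (2), the tuples with a given sequence $(\ell_j)$ have codimension at least the total cost.

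Suppose that the total cost is $\le\delta$. Then at least $r-\delta$ steps have cost $0$, and the increases of $\ell$ add up to at most $\delta$. Since $r>\ell(x)+2\delta$, some $\ell_j$ is zero. Hence $\ell_r\le\delta$.
\end{proof}

We also need a theorem of Gabber, Liu and Lorenzini~\cite[Theorem 2.1]{GLL}.

\begin{enumerate}
\item[(F)] Let $S$ be a Noetherian ring and $Z\subseteq\AAA^m_S$ a closed subset with $\dim Z<m$. If no fibre $Z_s$ contains all $k(s)$-points of $\AAA^m$, then some section of $\AAA^m_S$ avoids $Z$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{pr:cell}]
Put $S=B[\Delta^i]$. The unipotent radicals of $P,P^-,P_H,P_H^-$ are affine spaces over $B$. A long enough product of them gives a fibrewise dominant morphism $\AAA^a_B\to H\times G$ sending $0$ to $1$. On each geometric fibre, the product of $\delta+1$ copies of it is flat wherever one of the copies is flat, hence outside codimension $\delta+1$.

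Taking $r$ such products and multiplying as in Lemma~\ref{lem:codim}, we get a morphism $f_r$ from an affine space to the loop group, with $f_r(0)=1$. The restriction of $f_{r+1}$ to a coordinate subspace is $f_r$. By Lemmas~\ref{lem:open} and~\ref{lem:codim}, for large $r$ the closed set
$$Z=\{(s,v): f_r(v)\xi(s)\notin\Theta\}$$
has codimension $>\delta$ in every fibre over $\Spec S$.

Let $\Sigma$ be the set of $s$ for which $Z_s$ contains all rational points. The equations of $Z$ have bounded degree, so the residue fields at the points of $\Sigma$ are finite of bounded order. Since $S$ is Noetherian, $\Sigma$ is a finite set of closed points. By Lang's theorem and Lemma~\ref{lem:two}, each $\xi(s)$ with $s\in\Sigma$ is moved to $e$ by an element of $E_P(k(s)((t)))$. Lift these elements simultaneously to $E_P(S((t)))$, and scale the unipotent factors by a variable $z$. This gives $\epsilon(z)$ with $\epsilon(0)=1$ and $\epsilon(1)\xi(s)=e$ for $s\in\Sigma$.

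Replace $f_r$ by $f(v,z)=f_{r'}(v)\epsilon(z)$, where $r'\ge r$ is large for the family $\epsilon(z)\xi$. The corresponding set $Z\subseteq\AAA^m_S$ still has fibrewise codimension $>\delta$, and now no fibre contains all rational points.

Let $b=T_0\cdots T_i$. Over the locus $b=0$ the zero section avoids $Z$. So the preimage of $Z$ under multiplication by $b$ satisfies the hypotheses of (F), because $\dim S\le\delta$. Hence $f(bv)\xi\in\Theta(S)$ for some $v\in S^m$. The homotopy $\tau\mapsto f(\tau bv)\xi$ is constant on the faces. We conclude by Lemma~\ref{lem:open}.
\end{proof}

We will apply this as follows. Say that a regular local ring $R$ with a regular parameter $t$ is \emph{split along $t$} if it has a subring $B$ mapping isomorphically onto $R/t$, and $(G,\lambda)$ is defined over $B$. If $R$ is also good, then the torsors over $R[\Delta^i]$ that are trivial over $R_t[\Delta^i]$ are trivial. By patching,
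\begin{equation}\label{eq:S}
\cS_G:=G(R_t[\Delta^\bullet])/G(R[\Delta^\bullet])=\Gr_G(B[\Delta^\bullet]).
\end{equation}
This is a Kan complex, and $\AAA^1$-homotopies induce simplicial homotopies in it. For any local $R$, the coset space $\cS_G$ is the fibre of $\cX_G(R)\to\cX_G(R_t)$ over the trivial torsor.

\section{Proof of the main theorems}

Both proofs apply Lemma~\ref{lem:sheaf}(1) to a sheaf $F$ built from $\cX_G$. They use the following reduction.

\begin{lem}\label{lem:compl}
Let $R$ be a regular local ring with punctured spectrum $U$. Let $F$ be a compatible family of Zariski sheaves on $R$ and its successive completions along a regular system of parameters. Assume that $F$ has the patching property of Lemma~\ref{lem:exc}(2) for these completion maps and their localizations. Then $F(R)\to F(U)$ is a base change of $F(\hat R)\to F(\hat U)$.
\end{lem}
\begin{proof}
Let $R'$ be the completion along one parameter $t$. Patching on principal opens gives $F(U)\simeq F(U')\times_{F(R'_t)}F(R_t)$, and there is the same formula for $F(R)$. This proves the claim for $R'$ in place of $\hat R$. Now repeat with the other parameters.
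\end{proof}

If $\hat R=B'[[t]]$, then $(G,\lambda)$ is isomorphic to the base change of its reduction to $B'$, by smoothness of the scheme of isomorphisms. So in this case $\hat R_y$ is split along $t$ for every prime $y\ni t$.

\begin{proof}[Proof of Theorem~\ref{th:red}]
Let $E$ be a generically trivial torsor. It is Zariski locally trivial by Lemma~\ref{lem:two} or (A). Let $F$ be the fibre of $\cX_H\to\cX_G$ over $E$. We must show that $F(A)\neq\emptyset$. Since $F(L)\ne\emptyset$, it is enough to show that $F(R)\to F(U)$ is $0$-connected for every local ring $R$ of $A$ of positive dimension.

Let $S$ be a regular local $A$-algebra with a regular parameter $t$, and assume that $S$ contains a field or has dimension $\le2$. Then $\cX_H(S_t)$ is connected, by (C) or Theorem~\ref{th:PS}. So the fibres of $F(S)\to F(S_t)$ are fibres of $\cS_H\to\cS_G$.

Suppose that $S$ contains a field and is split along $t$. We claim that
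\begin{equation}\label{eq:HG}
\cS_H\to\cS_G\text{ is $m$-connected, where }m=\min\bigl(\delta(G,P),\delta(H,P_H)+1\bigr)-\dim S/t.
\end{equation}
Write $B=S/t$. Applied to $(H,P_H)$, the construction of \S\ref{sec:gr} gives the same scheme $Y$, and $Y(B)=E_{P_H}(B)e$. So by~\eqref{eq:S} and Proposition~\ref{pr:cell}, $\cS_G$ is connected if $m\ge0$, and $\cS_H$ is connected if $m\ge1$. An element of $\pi_i(\cS_G,\cS_H)$ with $1\le i\le m$ is given by an $i$-simplex of $\cS_G$ with one face coming from $\cS_H$ and the other faces equal to $e$. By Proposition~\ref{pr:cell} for $H$, we may assume that this face lies in $Y$. By the same proposition for $G$, we may then move the whole simplex into $Y\subseteq\Gr_H$. This proves~\eqref{eq:HG}.

In case (2), Lemmas~\ref{lem:exc} and~\ref{lem:compl} allow us to assume that $R$ is complete, so $R=B'[[t]]$. By~\eqref{eq:HG}, the map $F(R_y)\to F((R_y)_t)$ is $(\dim A-\dim R_y)$-connected for $y\ni t$. Lemma~\ref{lem:sheaf}(3) finishes the proof.

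In case (1), Lemma~\ref{lem:two} shows that $\cS_G$ is connected for $R$ and any regular parameter $t$. So $F(R)\to F(R_t)$ is $0$-connected, which settles the case $\dim R=1$. If $\dim R=2$, there are infinitely many non-associated regular parameters, so we can choose $t$ such that $R_{(t)}$ contains a field. By Lemma~\ref{lem:exc}(2), the map $F(R_{(t)})\to F(L)$ is a base change of the same map for the completion of $R_{(t)}$. It is $1$-connected by~\eqref{eq:HG}. Again Lemma~\ref{lem:sheaf}(3) applies.
\end{proof}

\begin{lem}\label{lem:tail}
If $n=n(G_L)\ge2$, then $G_L$ has a parabolic subgroup $P$ such that $C$ is of type $A_n$ with end vertex $\alpha_0$, and $\delta(G,P)\ge n-1$.
\end{lem}
\begin{proof}
By Tits' tables~\cite{Ti}, the following sets $J$, in Bourbaki's numbering, are unions of distinguished orbits. They have the required properties.
$$
\begin{array}{c|l}
\text{relative type}&\text{absolute type and }J\\ \hline
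A_r&\{2,r\}\\
G_2&G_2:\{1\};\quad D_4:\{1,3,4\};\quad E_6:\{4\};\quad E_8:\{7\}\\
B_r,\ D_r&D_4:\{3,4\};\quad\text{otherwise }\{3\}\\
F_4&F_4:\{3\};\quad E_6:\{3,5\};\quad E_7:\{4\};\quad E_8:\{6\}\\
E_6,\ E_7,\ E_8&E_6:\{1,5\};\quad E_7:\{5\};\quad E_8:\{3\}
\end{array}
$$
\end{proof}

For a parabolic subgroup of this type, $Y$ is a Severi--Brauer scheme with a section. So over a local ring we have $Y=\PP^n$ and $H=\SL_{n+1}$. We number the coordinates $e_0,\dots,e_n$ so that $P_H^-$ is the stabilizer of the line of $e_0$. The roots of $H$ are long roots of $G$. By Lemma~\ref{lem:K2}(2), the pullback of $\tilde G$ to $H$ is the Steinberg extension.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:PS} we may assume that $n=n(G_L)\ge2$. Let $\mathcal C$ be the class of rings obtained from $A$ by repeatedly localizing and completing local rings along a regular parameter. These are regular domains of dimension $\le n$ that are flat over $A$ and satisfy $(*)$. So Lemma~\ref{lem:K2} applies to them. They are good, by (A), (B) and Lemma~\ref{lem:good}. In particular $\Ker(A,G)=H^1_{Zar}(A,G)$.

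Let $\cK$ be the Eilenberg--Mac Lane sheaf with $\pi_i\cK(R)=H^{2-i}(R,\cK_2)$. By homotopy invariance, $\tilde G$ defines a morphism $\cX_G\to\cK$, which induces $c$ on $\pi_0$. We show by induction on the dimension that for every ring in $\mathcal C$ all fibres of $\cX_G\to\cK$ are non-empty and connected. This implies the theorem.

Fix a section of $\cK$ over such a ring and let $F$ be the fibre over it. By Lemma~\ref{lem:sheaf}(1), it is enough to show that $F(R)\to F(U)$ is $1$-connected for each of its local rings $R$. As $\cK(R)$ is connected, we may take $F$ to be the fibre over the base point.

Let $S\in\mathcal C$ be local with $\dim S\le\dim R$. Since $H^1(S,\cK_2)=0$, the space $F(S)$ is the classifying space of $\tilde G(S[\Delta^\bullet])$. This settles the case $\dim R=0$. If $t$ is a regular parameter of $S$, the Gersten complex gives
$$H^1(S_t,\cK_2)=0,\qquad H^0(S_t,\cK_2)/H^0(S,\cK_2)=(S/t)^*.$$
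The space $F(S_t)$ is connected by induction. So it is the classifying space of $\tilde G(S_t[\Delta^\bullet])$, and the fibre of $F(S)\to F(S_t)$ is
$$\tilde\cS=\tilde G(S_t[\Delta^\bullet])/\tilde G(S[\Delta^\bullet]).$$
This is a principal covering of $\cS_G$ with group $(S/t)^*$.

\emph{Step 1: the monodromy is surjective.} Assume that $G_S$ has a parabolic subgroup as in Lemma~\ref{lem:tail}. For $a\in S^*$, write $\mathrm{diag}(a,a^{-1},1,\dots,1)=w(a)w(-1)$, where $w(a)=x_{01}(a)x_{10}(-a^{-1})x_{01}(a)$. Scaling the six elementary factors by a variable gives a path $\gamma_a$ in $\SL_{n+1}$ from $1$ to this matrix. Then $\phi(\gamma_a)$ is a loop in $\cS_G$. Lift it to $\tilde G$ by means of the Steinberg generators. With $h(a)=w(a)w(-1)$, the lift ends at
$$w(at)w(-t)=h(at)h(t)^{-1}=\{a,t\}^{\pm1}h(a).$$
Since $h(a)\in\tilde G(S)$, the monodromy of this loop is the residue of $a^{\pm1}$.

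If $\dim R=1$, the parabolic subgroup extends from the fraction field to $R$, and $\cS_G$ is connected by Lemma~\ref{lem:two}. So $\tilde\cS$ is connected, as required.

\emph{Step 2: if moreover $S$ is split along $t$, then $\tilde\cS$ is $(n-\dim S)$-connected.} Write $B=S/t$, and let $i\le n-\dim S$, so that $i+\dim B\le n-1$. By~\eqref{eq:S} and Proposition~\ref{pr:cell}, every element of $\pi_i\cS_G$ is represented by a point of $\PP^n(B[\Delta^i])$. In particular $\cS_G$ is connected.

For $i\ge1$, lift this point to a unimodular vector $u$ over $B[\Delta^i]$. On each face, $u$ is a multiple of $e_0$ by an element of $B^*$. If $i\ge2$, the faces meet, so we may assume that $u=e_0$ on all of them. If $i=1$, we may assume that $u$ goes from $e_0$ to $ae_0$.

Any two unimodular vectors $u,u'$ that agree on the faces are homotopic relative to the faces. Indeed, let $b=T_0\cdots T_i$, and consider
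$$(1-\tau)u+\tau u'+\tau(1-\tau)b\,v,\qquad v\in B[\Delta^i][\tau]^{n+1}.$$
Over each point of $\Spec B[\Delta^i][\tau]$, at most one value of $v$ makes this vector vanish. This base has dimension $\le n$. So by (F) the vector is unimodular for some $v$.

Hence $\pi_i\cS_G=0$ if $i\ge2$. If $i=1$, every loop is homotopic to some $\phi(\gamma_a)e$, and it is null-homotopic when $a=1$. By Step 1 the monodromy $\pi_1\cS_G\to B^*$ is then bijective. It is surjective in any case, and Step 2 follows.

\emph{Step 3: $\dim R\ge2$.} The sheaf $\cK$ has the patching property, because cohomology with supports in $t=0$ is computed by the part of the Gersten complex supported there. So by Lemmas~\ref{lem:exc} and~\ref{lem:compl} we may assume that $R$ is complete.

By $(*)$ and Cohen's structure theorem, $R$ is a power series ring over a field or over a complete discrete valuation ring. (In mixed characteristic, the latter ring is $\hat O\otimes_{W(\kappa)}\Lambda$, where $\kappa$ is the perfect residue field of $O$ and $\Lambda$ is a Cohen ring of $R$.) Thus $R=B'[[t]]$.

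The scheme of parabolic subgroups of the type given by Lemma~\ref{lem:tail} is smooth and projective, and it has a point over the fraction field. Specializing along a regular system of parameters gives a point over the residue field, which lifts to $R$. So Step 2 applies to $S=R_y$ for every $y\ni t$, and $F(R_y)\to F((R_y)_t)$ is $(1+n-\dim R_y)$-connected. Since $n\ge\dim R$, Lemma~\ref{lem:sheaf}(3) shows that $F(R)\to F(U)$ is $1$-connected.
\end{proof}

\begin{prop}\label{pr:sharp}
Let $G$ be a split simple group, not of type $G_2$. There is a smooth affine variety of dimension $n(G)+1$ over $\mathbb R$ or $\mathbb C$ that carries a non-trivial, Zariski locally trivial $G$-torsor $E$ with $c(E)=0$.
\end{prop}
\begin{proof}
We induce $E$ along a homomorphism $\SL_r\to G$ from a vector bundle $V$ with trivial determinant and $c_2(V)=0$. Then $c(E)=0$, since $c(E)$ is a multiple of $c_2(V)$.

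For types $C_r$ and $A_1$, let $V$ be the tangent bundle of the real sphere $S^2$, which is stably trivial. On real points, $E$ gives a $U(r)$-bundle with first Chern number $\pm2$. So $E$ is non-trivial.

For $F_4$, take the tangent bundle of $S^4$ and $\SL_4=\mathrm{Spin}_6\subseteq F_4$. The $26$-dimensional orthogonal representation gives the sum of $\Lambda^2V$, two hyperbolic spaces on $V$, and a trivial space. Its positive part on $S^4$ is stably one of the halves $\Lambda^\pm V$. This has Pontryagin number $\pm4$, so $E$ is non-trivial.

In the other cases put $m=n(G)+1\ge3$. Let $X$ be an affine open in a complex abelian variety of dimension $m$. By the theorem of Mumford and Roitman, some point of $X$ has a class $v\in K_0(X)$ of infinite order. By Serre's splitting theorem, for each $r\ge m$ there is a bundle $V$ of class $r+v$. It has trivial determinant and $c_2(V)=0$. Modulo torsion, we have $v^2=0$, $v^\vee=(-1)^mv$ and $\lambda^kv=(-1)^{k-1}k^{m-1}v$. For a suitable representation of $G$, the bundle associated with $E$ is as follows, up to trivial summands.
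$$
\begin{array}{c|c|c|c|c}
G&m&r&\text{bundle}&\text{coefficient of }v\\ \hline
A&3&3&V&1\\
B,\ D&4&4&\Lambda^2V&-4\\
E_6&5&6&\Lambda^2V+2V^\vee&-12\\
E_7&6&8&\Lambda^2V+\Lambda^2V^\vee&-48\\
E_8&8&9&V\otimes V^\vee+\Lambda^3V+\Lambda^3V^\vee&2160
\end{array}
$$
The coefficients are non-zero, so $E$ is non-trivial.
\end{proof}

\section{Nisnevich conjecture}

Let $(R,m)$ be a regular local ring, $u\in m\setminus m^2$, and $G$ an isotropic simple $R$-group. A conjecture of Nisnevich~\cite{Ni} predicts that $H^1_{Zar}(R_u,G)=1$. When $R$ contains a field, this is statement (C), proved by Fedorov and \v Cesnavi\v cius. Panin and Stavrova~\cite{PS} proved it for $\dim R=2$. They also proved it for $\dim R=3$ when $R$ is essentially smooth over a discrete valuation ring with perfect residue field and $G$ is defined over that ring. In the following theorem $R$ may be ramified, and $G$ need not extend to $R$.

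\begin{thm}
Let $(R,m)$ be a regular local ring with fraction field $L$, let $0\ne u\in m$, and let $G$ be a simple $R_u$-group. Then $\Ker(R_u,G)=1$ in each of the following cases.
\begin{enumerate}
\item $G_L$ is isotropic, $\dim R\le n(G_L)+1$, and $(*)$ holds for $R_u$; for instance, $R_u$ contains a field.
\item $\dim R=3$, and $G$ has a parabolic subgroup of a type listed in Lemma~\ref{lem:tail}.
\item $\dim R=3$, $u\notin m^2$, and $G$ has a parabolic subgroup with $\dim U_+=1$; for instance, $G$ is quasi-split.
\end{enumerate}
\end{thm}
\begin{proof}
We have $\dim R_u=\dim R-1$ and $K_0(R_u)=\mathbb Z$. In the coniveau spectral sequence for $K$-theory, the only differential that can hit $\CH^2(R_u)$ starts from the group of units. It vanishes, since units lift to $K_1$. So $\CH^2(R_u)$ is a subquotient of the rank zero part of $K_0(R_u)$, and it is zero. Now (1) follows from Theorem~\ref{th:main}.

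In cases (2) and (3) we have $H=\SL(V)$ for a projective $R_u$-module $V$ of rank $\ge3$ or $2$, respectively. By Theorem~\ref{th:red}(1) it is enough to show that all projective modules of that rank are free. In (2) this is Bass's cancellation theorem. In (3) it is a theorem of Gabber~\cite{Ga}.
\end{proof}

\begin{thebibliography}{AHW3}

\bibitem[AHW1]{AHW1} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\mathbb A^1$-homotopy theory I}, Duke Math. J. 166 (2017).

\bibitem[AHW2]{AHW2} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\mathbb A^1$-homotopy theory II}, Geom. Topol. 22 (2018).

\bibitem[AHW3]{AHW3} A. Asok, M. Hoyois, M. Wendt, \emph{Generically split octonion algebras and $\mathbb A^1$-homotopy theory}, Algebra Number Theory 13 (2019).

\bibitem[Bl]{Bl} S. Bloch, \emph{A note on Gersten's conjecture in the mixed characteristic case}, Contemp. Math. 55 (1986).

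\bibitem[BS]{BS} R. Bott, H. Samelson, \emph{Applications of the theory of Morse to symmetric spaces}, Amer. J. Math. 80 (1958).

\bibitem[BT]{BT} F. Bruhat, J. Tits, \emph{Groupes r\'eductifs sur un corps local II}, Publ. Math. IH\'ES 60 (1984).

\bibitem[BD]{BD} J.-L. Brylinski, P. Deligne, \emph{Central extensions of reductive groups by $K_2$}, Publ. Math. IH\'ES 94 (2001).

\bibitem[\v C]{Ce} K. \v Cesnavi\v cius, \emph{Torsors on the complement of a smooth divisor}, arXiv:2204.08233.

\bibitem[\v CF]{CF} K. \v Cesnavi\v cius, R. Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups}, arXiv:2311.08660.

\bibitem[CM]{CM} D. Clausen, A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979).

\bibitem[Fa]{Fa} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).

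\bibitem[FP]{FP} R. Fedorov, I. Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES 122 (2015).

\bibitem[Ga]{Ga} O. Gabber, \emph{Some theorems on Azumaya algebras}, Lecture Notes in Math. 844, Springer, 1981.

\bibitem[GLL]{GLL} O. Gabber, Q. Liu, D. Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. 164 (2015).

\bibitem[Gi]{Gil} P. Gille, \emph{Le probl\`eme de Kneser--Tits}, Ast\'erisque 326 (2009).

\bibitem[GiL]{GL} H. Gillet, M. Levine, \emph{The relative form of Gersten's conjecture over a discrete valuation ring: the smooth case}, J. Pure Appl. Algebra 46 (1987).

\bibitem[Gu]{Guo} N. Guo, \emph{Grothendieck--Serre for quasi-split groups over two-dimensional regular local rings}, arXiv:2611.29864.

\bibitem[GuL]{GuL} N. Guo, F. Liu, \emph{The Bass--Quillen conjecture for torsors over valuation rings}, arXiv:2503.10163.

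\bibitem[Ha]{Har} G. Harder, \emph{Halbeinfache Gruppenschemata \"uber Dedekindringen}, Invent. Math. 4 (1967).

\bibitem[Ni]{Ni} Y. Nisnevich, \emph{Rationally trivial principal homogeneous spaces, purity and arithmetic of reductive group schemes over extensions of two-dimensional regular local rings}, C. R. Acad. Sci. Paris 309 (1989).

\bibitem[Pa1]{Pa1} I. Panin, \emph{The equicharacteristic case of the Gersten conjecture}, Proc. Steklov Inst. Math. 241 (2003).

\bibitem[Pa2]{Pa2} I. Panin, \emph{Proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing a field}, Izv. Math. 84 (2020).

\bibitem[PS]{PS} I. Panin, A. Stavrova, \emph{On a theorem of Harder}, arXiv:2502.19223.

\bibitem[PeS]{PeS} V. Petrov, A. Stavrova, \emph{Elementary subgroups of isotropic reductive groups}, St. Petersburg Math. J. 20 (2009).

\bibitem[SGA3]{SGA3} M. Demazure, A. Grothendieck, \emph{Sch\'emas en groupes}, Lecture Notes in Math. 151--153, Springer, 1970.

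\bibitem[St]{St} A. Stavrova, \emph{$\mathbb A^1$-invariance of non-stable $K_1$-functors in the equicharacteristic case}, Indag. Math. 33 (2022).

\bibitem[Ti]{Ti} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9 (1966).

\bibitem[We]{We} M. Wendt, \emph{On stably trivial spin torsors over low-dimensional schemes}, arXiv:1704.07768.

\end{thebibliography}

\end{document}
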